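\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nrmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\bF}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\title{Ulam stability implies nuclearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a C$^*$-algebra which is Ulam stable with respect to von Neumann algebras is nuclear. More precisely, every non-nuclear C$^*$-algebra admits linear complete contractions into a II$_\infty$ factor that have arbitrarily small multiplicative defect and remain at a fixed distance from all completely positive maps. As a consequence, Johnson's stability theorem for $*$-homomorphisms characterizes nuclearity. The same construction shows that Christensen's near inclusion theorem characterizes injectivity. Finally, we prove that stability fails for maps into any properly infinite von Neumann algebra that is not injective.
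\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Rigidity problems for corona algebras have drawn attention to maps that respect the operations of a C$^*$-algebra up to a uniformly small error. Following \cite{MV,AFT}, a map $\phi:A\to B$ between C$^*$-algebras is an \emph{$\e$-$*$-homomorphism} if, for all contractions $a,b\in A$ and all scalars $z$ with $|z|\leq 1$:
\begin{enumerate}
\item $\phi(a)$ is a contraction;
\item $\|\phi(a+b)-\phi(a)-\phi(b)\|\leq\e$ and $\|\phi(za)-z\phi(a)\|\leq \e$;
\item $\|\phi(ab)-\phi(a)\phi(b)\|\leq \e$ and $\|\phi(a^*)-\phi(a)^*\|\leq \e$.
\end{enumerate}
The algebra $A$ is \emph{Ulam stable with respect to von Neumann algebras} if for every $\gamma>0$ there is $\e>0$ such that each $\e$-$*$-homomorphism from $A$ into a von Neumann algebra $N$ is within $\gamma$, uniformly on the unit ball, of a $*$-homomorphism $A\to N$.

For linear maps, Johnson \cite{J88} proved such a statement whenever $A$ is amenable, that is, nuclear. McKenney and Vignati \cite{MV} removed linearity for AF algebras. Alekseev, Farah, and Thom \cite{AFT} did so for abelian algebras and for stably finite classifiable algebras, and they also proved stability for maps from $\B(H)$ to itself. Some condition on the target is needed, by an example of Johnson \cite{J82}. On the other hand, it is pointed out in \cite{AFT} that the known results left open the possibility that \emph{all} C$^*$-algebras are Ulam stable with respect to von Neumann algebras.

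We prove that \emph{no non-nuclear C$^*$-algebra is Ulam stable with respect to von Neumann algebras} (Corollary \ref{nuclear}). The maps that witness this are linear and completely contractive, and their distance from every completely positive map is bounded below by an absolute constant. For linear maps, stability is therefore equivalent to nuclearity.

The problem is closely tied to perturbation theory. Christensen \cite{Ch} showed that an injective von Neumann algebra which is nearly contained in another von Neumann algebra can be moved into it by a unitary close to $1$. We show that this fails for every non-injective von Neumann algebra (Corollary \ref{near}). Close separable C$^*$-algebras that are not unitarily conjugate are constructed in \cite{OAI}. We also recall an announcement, in the same collection of preprints, of particular near inclusions of von Neumann algebras with no small implementing unitary. We have not been able to consult it. We claim no priority for the bare existence of such examples, or of the nonlinear approximate homomorphisms that they would provide; our concern is to treat every algebra, and to do so with linear maps.

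The proof has three steps. Ioana \cite{Io} and Roydor \cite{Ro} recently showed that C$^*(\bF_2\times \bF_2)$ fails the local lifting property. In Section \ref{commuting} we extract from this almost commuting contractions that are far from all compressions of commuting symmetries. In Section \ref{free} we use these contractions as operator-valued parameters in the representations of Pytlik and Szwarc \cite{PS}. This turns an error that is small on generators into one that is small on an entire group von Neumann algebra. In Section \ref{bernoulli} we use a random walk indexed by a tree to couple a free group to an arbitrary non-injective von Neumann algebra. The steps are combined in Section \ref{main}. The last section treats near inclusions, and then exchanges the roles of domain and target.

We use \cite{BO} as a reference for completely positive (c.p.) maps, tensor products, and nuclearity, and \cite{Ta} for the structure of von Neumann algebras.

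\section{Almost commuting contractions}\label{commuting}

Throughout, $\Gamma$ is the free product of three copies of $\Z/2\Z$, $S\subset \Gamma$ is the set of its three generating involutions, and $G:=\Gamma\times \Gamma$. A \emph{triple} on a Hilbert space $K$ is a family $C=(C_s)_{s\in S}$ in $\B(K)$. We put $\|C\|:=\max_s\|C_s\|$ and $\|[C,D]\|:=\max_{s,t}\|[C_s,D_t]\|$.

A function $b$ from a discrete group into $\B(K)$ is \emph{positive definite} if it has the form $b(g)=V^*\theta(g)V$ for a unitary representation $\theta$ and a bounded operator $V$. Equivalently, $b$ extends to a c.p.\ map on the full group C$^*$-algebra. For triples $C,D$ on $K$, set
\[
d(C,D):=\inf_b\ \max_{s\in S}\ \max\{\|b(e,e)-1\|,\ \|b(s,e)-C_s\|,\ \|b(e,s)-D_s\|\},
\]
where $b:G\to \B(K)$ ranges over the positive definite functions.

We need two facts about the local lifting property (LLP).

\begin{fact}[Kirchberg \cite{K93,K94}]\label{kirchberg}
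A C$^*$-algebra $A$ has the LLP if and only if $A\otimes_{\min}\B(\ell^2)=A\otimes_{\max}\B(\ell^2)$. The algebra C$^*(\bF_\infty)$ has the LLP.
\end{fact}

\begin{fact}[Ioana \cite{Io}, Roydor \cite{Ro}]\label{IR}
C$^*(\bF_2\times \bF_2)$ does not have the LLP.
\end{fact}

The words of even length in $\Gamma$ form a copy of $\bF_2$. Hence C$^*(\bF_2\times \bF_2)$ is the range of a conditional expectation on C$^*(G)$, and so C$^*(G)$ fails the LLP as well.

The idea of expressing the LLP as a perturbation property of c.p.\ maps appears in \cite{GS}, and its relation to almost commuting operators is studied in \cite{ES}. Here is the version that we need.

\begin{prop}\label{triples}
There is $c\in(0,1)$ such that, for every $\eta>0$, there are self-adjoint triples $C,D$ on $\ell^2$ with
\[
\|C\|,\|D\|\leq 1-c,\qquad \|[C,D]\|<\eta,\qquad d(C,D)\geq c.
\]
\end{prop}

\begin{proof}
It is enough to find triples $C^j,D^j$ of self-adjoint contractions such that $\|[C^j,D^j]\|\to 0$ and $d(C^j,D^j)\not\to 0$. Indeed, we may then pass to a subsequence on which $d\geq 2c$ and multiply the triples by $1-c$.

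Write $A:=\mathrm C^*(G)=B/J$ with $B:=\mathrm C^*(\bF_\infty)\subset \B(\ell^2)$. For $g\in G$ fix a lift $\tilde g\in B$. Choose the lifts $x_s$ of $(s,e)$ and $y_s$ of $(e,s)$ to be self-adjoint contractions. Let $(a_j)$ be an approximate unit of $J$ that is quasicentral in $B$, put $h_j:=1-a_j$, and set
\[
C^j_s:=h_j^{1/2}x_sh_j^{1/2},\qquad D^j_s:=h_j^{1/2}y_sh_j^{1/2}.
\]
Since $[x_s,y_t]\in J$, we have $\|[C^j,D^j]\|\to 0$. Assume that $d(C^j,D^j)\to 0$, and let $\theta_j:A\to \B(\ell^2)$ be c.p.\ maps witnessing this. In particular, $\|\theta_j\|_{\cb}\to 1$. We will show that $A$ has the LLP.

Choose $l(j)\geq j$ so that $k_j:=h_{l(j)}$ satisfies $\|a_jk_j\|\to 0$. Represent $\ell^\infty(\B(\ell^2))/c_0(\B(\ell^2))$ faithfully, and regard $B$ as a subalgebra by means of constant sequences. Our sequences define elements $h,k$ of this algebra and a unital c.p.\ map $\theta$ from $A$ into it. Both $h$ and $k$ commute with $B$ and annihilate $J$, and $hk=k$. Thus the range projection $p$ of $k$ commutes with $B$, annihilates $J$, and satisfies $hp=p$. It follows that $g\mapsto p\tilde g$ is a unitary representation of $G$ on the range of $p$, and that
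\[
p\theta(s,e)p=phx_sp=px_s,\qquad p\theta(e,s)p=py_s.
\]
The generators of $G$ therefore lie in the multiplicative domain of $p\theta(\cdot)p$. Hence $p\theta(g)p=p\tilde g$ for all $g\in G$, and consequently
\begin{equation}\label{cutdown}
\|k_j\theta_j(g)k_j-k_j\tilde gk_j\|\to 0\qquad (g\in G).
\end{equation}

Let $z=\sum_g g\otimes z_g$ be a finite sum with $z_g\in \B(\ell^2)$. Each $k_j\tilde gk_j$ is a lift of $g$. Using Fact \ref{kirchberg} for $B$ and then \eqref{cutdown}, we get
\begin{align*}
\|z\|_{\max}&\leq \Big\|\sum_g k_j\tilde gk_j\otimes z_g\Big\|_{\min}\\
&=\Big\|\sum_g k_j\theta_j(g)k_j\otimes z_g\Big\|_{\min}+o(1)\leq \|z\|_{\min}+o(1).
\end{align*}
So $A$ has the LLP, which is a contradiction.
\end{proof}

\section{Almost representations of a free group}\label{free}

We will measure errors in the following operator-valued Schur multiplier norm.

\begin{df}
For a set $Y$ and a kernel $k:Y\times Y\to \B(K)$, let $\|k\|_{\Sch}$ be the infimum of $\sup_x\|\alpha(x)\|\sup_y\|\beta(y)\|$ over all factorizations $k(x,y)=\alpha(x)^*\beta(y)$, where the $\alpha(x)$ and $\beta(y)$ are operators from $K$ to a common Hilbert space. For a function $f$ on a group, $\|f\|_{\Sch}$ denotes the norm of the kernel $f(x^{-1}y)$.
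\end{df}

This norm dominates the supremum norm, is countably subadditive, and does not increase under pullback along a map of sets. It is submultiplicative for pointwise tensor products. Multiplying $k(x,y)$ on the left by a contraction depending on $x$, or on the right by a contraction depending on $y$, does not increase it. A group representation $\tau$ satisfies $\|\tau\|_{\Sch}\leq \sup_g\|\tau(g)\|^2$.

\subsection{Representations with operator parameters}
For scalar triples, the following construction and the proof of Lemma \ref{ps} are due to Pytlik and Szwarc \cite{PS}. Operator-valued positive definite functions of the same kind were considered by Bo\.zejko \cite{Boz}.

The Cayley graph of $\Gamma$ is a tree, and left translations preserve the label $s$ of each edge $\{x,xs\}$. For $x\neq e$, let $\ell(x)\in S$ be the last letter of $x$. Given a triple $C$ on $K$, define $R_C$ on $\ell^2(\Gamma)\otimes K$ by
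\[
R_C(\delta_e\otimes \xi):=0,\qquad R_C(\delta_x\otimes \xi):=\delta_{x\ell(x)}\otimes C_{\ell(x)}\xi\quad (x\neq e).
\]
Thus $R_C$ moves one step towards $e$. On finitely supported vectors $R_C$ is locally nilpotent, so $1-R_C$ is invertible there. With $\lambda$ denoting left translation, we obtain a representation of $\Gamma$ on these vectors by setting
\[
\tau_C(g):=(1-R_C)^{-1}\lambda(g)(1-R_C).
\]

\begin{lemma}\label{ps}
If $\|C\|\leq r<1$, then $\|\tau_C(g)\|\leq \frac{1+r}{1-r}$ for all $g\in \Gamma$.
\end{lemma}

\begin{proof}
The operator $R_C^g:=\lambda(g)R_C\lambda(g)^{-1}$ moves one step towards $g$. It agrees with $R_C$ on vectors supported off the geodesic $[e,g]$. Both operators preserve $\ell^2([e,g])\otimes K$ and act there as weighted shifts of norm at most $r$. Hence
\begin{equation}\label{expansion}
\tau_C(g)\lambda(g)^{-1}=(1-R_C)^{-1}(1-R_C^g)=1+\sum_{m=0}^{|g|}R_C^m(R_C-R_C^g),
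\end{equation}
and the right-hand side has norm at most $1+2r/(1-r)$.
\end{proof}

Suppose now that $C$ is self-adjoint and $\|C\|<1$. Put $\Delta_s:=(1-C_s^2)^{1/2}$. Let $T_C$ be the diagonal operator that acts as $1$ on $\delta_e\otimes K$ and as $\Delta_{\ell(x)}$ on $\delta_x\otimes K$ for $x\neq e$, and set
\[
\sigma_C(g):=T_C\tau_C(g)T_C^{-1}.
\]
For $x\notin\{e,s\}$ we have $\ell(sx)=\ell(x)$, and both $\tau_C(s)$ and $\sigma_C(s)$ agree with $\lambda(s)$ on $\delta_x\otimes K$. On $(\delta_e\otimes K)\oplus(\delta_s\otimes K)$, a direct computation gives
\begin{equation}\label{halmos}
\tau_C(s)=\begin{pmatrix}C_s&1-C_s^2\\ 1&-C_s\end{pmatrix},\qquad
\sigma_C(s)=\begin{pmatrix}C_s&\Delta_s\\ \Delta_s&-C_s\end{pmatrix}.
\end{equation}
So $\sigma_C$ is a unitary representation of $\Gamma$.

The next lemma says that, up to a small error, the entire representation $\sigma_C$ involves only finitely many functions of $C$. Let $\mathcal A_r$ be the universal unital C$^*$-algebra generated by a self-adjoint triple of norm at most $r$. For $f\in \mathcal A_r$, we write $f(C)$ for the evaluation of $f$ at such a triple.

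\begin{lemma}\label{finite}
Fix $r\in(0,1)$ and $\e>0$. There are finitely many $f_i\in \mathcal A_r$ and functions $B_i:\Gamma\to \B(\ell^2(\Gamma))$ with $\|B_i\|_{\Sch}<\infty$ such that
\[
\Big\|\sigma_C-\sum_i B_i\otimes f_i(C)\Big\|_{\Sch}<\e
\]
for every self-adjoint triple $C$ with $\|C\|\leq r$.
\end{lemma}

\begin{proof}
For a word $w=s_1\cdots s_m$ in the free monoid on $S$, put $C_w:=C_{s_1}\cdots C_{s_m}$. By \eqref{expansion}, there are operators $A_w(g)\in \B(\ell^2(\Gamma))$, independent of $C$, such that
\[
\tau_C(g)=\sum_w A_w(g)\otimes C_w
\]
for every triple $C$. For each $g$ the sum is finite.

Take for $C_s$ one half of the left creation operator on the $\ell^2$-space of the free monoid. Then $2^{-|w|}A_w$ is a matrix entry of $\tau_C$ in the second tensor leg. Lemma \ref{ps} gives $\|A_w\|_{\Sch}\leq 9\cdot 2^{|w|}$.

Now let $\|C\|\leq r$ and fix $t>1$ with $tr<1$. Integrating against Haar measure on the circle, we have
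\[
\sum_{|w|=m}A_w(x^{-1}y)\otimes C_w=\int_{\mathbb T}(tz)^{-m}\,\tau_{tzC}(x^{-1})\tau_{tzC}(y)\,dz.
\]
This is a factorization through $L^2(\mathbb T;\ell^2(\Gamma)\otimes K)$, so
\[
\Big\|\sum_{|w|=m}A_w\otimes C_w\Big\|_{\Sch}\leq t^{-m}\Big(\frac{1+tr}{1-tr}\Big)^2.
\]
For self-adjoint $C$ we have $\|T_C\|\leq 1$ and $\|T_C^{-1}\|\leq (1-r^2)^{-1/2}$. Hence, for some $m_0$ depending only on $r$ and $\e$, the function
\begin{equation}\label{truncation}
T_C\Big(\sum_{|w|\leq m_0}A_w\otimes C_w\Big)T_C^{-1}
\end{equation}
is at distance less than $\e$ from $\sigma_C$ in $\|\cdot\|_{\Sch}$. Finally, $T_C^{\pm1}=\sum_{a\in S\cup\{e\}}q_a\otimes \Delta_a^{\pm 1}$, where $\Delta_e:=1$ and the $q_a$ are fixed diagonal projections. So \eqref{truncation} is the sum of the finitely many terms $q_aA_wq_b\otimes \Delta_aC_w\Delta_b^{-1}$.
\end{proof}

\subsection{Combining the two factors}
From now on, $F:=\bF_6$. Sending the free generators to the six generators of $G$ gives a surjection $F\to G$, which we write as $g\mapsto (g_1,g_2)$. Let $F_0$ be its kernel.

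\begin{prop}\label{quasirep}
There is $\kappa>0$ such that, for every $\e>0$, there are functions $U,Q:F\to \B(\ell^2)$ with the following properties.
\begin{enumerate}
\item Each $U(g)$ is unitary, $U(e)=1$, and $\|U(gh)-U(g)U(h)\|\leq \e$ for all $g,h\in F$.
\item The kernel $k(x,y):=Q(x^{-1}y)-U(x)^*U(y)$ satisfies $\|k\|_{\Sch}<\e$. In particular, $\|Q(g)-U(g)\|\leq \e$ for all $g$.
\item If $w_0:F\to \B(\cH)$ is a unitary representation with almost invariant unit vectors and $h:F\to \B(\cH\otimes \ell^2)$ is positive definite, then
\[
\sup_{g\in F}\|h(g)-w_0(g)\otimes U(g)\|\geq \kappa.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $c$ be as in Proposition \ref{triples}, and put $r:=1-c$ and $\kappa:=c/5$. Take $C,D$ from that proposition, for an $\eta$ to be specified. We work on the separable space $\ell^2(\Gamma)\otimes\ell^2(\Gamma)\otimes \ell^2$. Here $\sigma_C$ acts on the first and third legs, and $\sigma_D$ on the second and third.

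For fixed $f,f'\in \mathcal A_r$, polynomial approximation shows that $\|[f(C),f'(D)]\|\to 0$ as $\eta\to 0$. Lemma \ref{finite} holds with arbitrarily small error, and its functions $B_i$ are bounded. It follows that, as $\eta\to 0$,
\begin{equation}\label{uniform}
\sup_{y\in \Gamma}\|[f(C),\sigma_D(y)]\|\to 0\quad\text{and}\quad \sup_{x,y\in \Gamma}\|[\sigma_C(x),\sigma_D(y)]\|\to 0.
\end{equation}
Fix $B_i,f_i$ as in Lemma \ref{finite} with error $\e/2$, and define
\[
U(g):=\sigma_C(g_1)\sigma_D(g_2),\qquad Q(g):=\sum_i B_i(g_1)\otimes f_i(C)\sigma_D(g_2).
\]
By \eqref{uniform}, (1) holds when $\eta$ is small enough.

For (2), we have $U(x)^*U(y)=\sigma_D(x_2)^*\sigma_C(x_1^{-1}y_1)\sigma_D(y_2)$. In $\|\cdot\|_{\Sch}$, this kernel is at distance less than $\e/2$ from
\[
\sum_i B_i(x_1^{-1}y_1)\otimes \sigma_D(x_2)^*f_i(C)\sigma_D(y_2).
\]
The latter differs from $Q(x^{-1}y)$ by
\[
\sum_i B_i(x_1^{-1}y_1)\otimes [\sigma_D(x_2)^*,f_i(C)]\,\sigma_D(y_2).
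\]
This difference has norm at most $\sum_i\|B_i\|_{\Sch}\sup_{y}\|[\sigma_D(y),f_i(C)]\|$, which is less than $\e/2$ for small $\eta$ by \eqref{uniform}.

For (3), let $\gamma$ be the supremum in question. Compress $h$ by almost invariant unit vectors of $w_0$ and take a pointwise weak$^*$ cluster point. This gives a positive definite function on $F$ that is uniformly within $\gamma$ of $U$. Compress it further to $\delta_e\otimes\delta_e\otimes \ell^2$, and write the result as $b(g)=V^*\theta(g)V$. By \eqref{halmos}, the values of $b$ at the six generators are within $\gamma$ of the corresponding $C_s$ and $D_s$. Moreover, $\|b(n)-1\|\leq \gamma$ for all $n\in F_0$. Hence, for $n\in F_0$,
\[
\|\theta(n)V\xi-V\xi\|^2=2\operatorname{Re}\langle (b(e)-b(n))\xi,\xi\rangle\leq 4\gamma\|\xi\|^2.
\]
Let $p$ be the projection onto the $\theta(F_0)$-invariant vectors. The vector $pV\xi$ lies in the closed convex hull of $\theta(F_0)V\xi$, so $\|(1-p)V\|^2\leq 4\gamma$. Since $F_0$ is normal, $p$ commutes with $\theta(F)$, and $b'(g):=V^*p\theta(g)V$ defines a positive definite function on $G$. Furthermore,
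\[
\|b(g)-b'(g)\|=\|V^*(1-p)\theta(g)(1-p)V\|\leq 4\gamma.
\]
Therefore $c\leq d(C,D)\leq 5\gamma$.
\end{proof}

\begin{nrmk}
The passage to $F_0$-invariant vectors is a familiar device in the theory of uniform almost representations of groups; see \cite{BOT}. Property (2) is what will allow us to extend an almost representation linearly to a von Neumann algebra.
\end{nrmk}

\section{A Bernoulli action in the commutant}\label{bernoulli}

To apply Proposition \ref{quasirep} to an arbitrary non-injective algebra, we need a substitute for a free subgroup. For nonamenable groups, the theorem of Gaboriau and Lyons \cite{GL} is used in this way in \cite{MO,Al}. We rely instead on the transience of random walks indexed by a tree (compare \cite{BP}). The required spectral gap comes from the following criterion.

\begin{fact}[Connes \cite{Co}; Haagerup {\cite[Lemma 2.2]{H85}}]\label{ch}
If $L$ is a finite von Neumann algebra that is not injective, then there are a nonzero central projection $z\in L$ and unitaries $w_1,\ldots,w_n\in zL$ such that $\|\sum_i w_i\otimes \overline{w_i}\|_{\min}<n$.
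\end{fact}

For the rest of this section, $M$ is a non-injective von Neumann algebra in standard form on $H$, with modular conjugation $J$.

\begin{lemma}\label{gap}
There are a nonzero projection $p\in M'$, unitaries $u_1,\ldots,u_n\in M$ and $v_1,\ldots,v_n\in pM'p$, and unit vectors $\xi_k\in pH$ such that
\[
\lim_k\|u_iv_i\xi_k-\xi_k\|=0\quad (1\leq i\leq n)\qquad\text{and}\qquad \Big\|\frac1n\sum_i v_i\otimes \overline{v_i}\Big\|_{\min}\leq \frac1{12}.
\]
\end{lemma}

\begin{proof}
We first reduce to a finite algebra, as in \cite{H85}. Some central summand of $M$ contains a non-injective semifinite von Neumann subalgebra $L$ that is the range of a conditional expectation $\mathbb E$, not necessarily normal. This is clear if the semifinite part of $M$ is not injective. Otherwise, the type III part is not injective, and it has the form $L\rtimes \mathbb R$ with $L$ semifinite \cite[Theorem XII.1.1]{Ta}. Then $L$ is not injective, because crossed products by $\mathbb R$ preserve injectivity \cite[Proposition 6.8]{Co}. Averaging the dual action with an invariant mean gives $\mathbb E$.

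The finite projections $q\in L$ increase to the unit of $L$. If each $qLq$ were the range of a conditional expectation $\mathbb E_q$ on $\B(qH)$, then a cluster point of the maps $x\mapsto \mathbb E_q(qxq)$ would show that $L$ is injective. So some $qLq$ is not injective. By Fact \ref{ch}, after shrinking $q$ we find unitaries $w_1,\ldots,w_n\in qLq$ with $\|\sum_i w_i\otimes\overline{w_i}\|_{\min}<n$.

Composing $\mathbb E$ with a tracial state of $qLq$ gives a state on $qMq$ that is invariant under each $\operatorname{Ad}w_i$. By Day's convexity argument, there are normal states $\omega_k$ on $qMq$ with $\|\omega_k\circ\operatorname{Ad}w_i-\omega_k\|\to 0$ for each $i$. Regard $\omega_k$ as a state on $M$ supported under $q$, and let $\xi_k$ be its representing vector in the positive cone. Put
\[
u_i:=w_i+(1-q),\qquad p:=JqJ,\qquad v_i:=Jw_iJ.
\]
Then $\xi_k\in pH$, and $u_iv_i\xi_k=u_iJu_iJ\xi_k$ is the vector in the positive cone that represents $\omega_k(u_i^*\,\cdot\,u_i)$. The Powers--St\o rmer inequality \cite[Lemma 2.10]{H75} gives $\|u_iv_i\xi_k-\xi_k\|\to 0$. Also, $\|\frac1n\sum_i v_i\otimes\overline{v_i}\|_{\min}<1$.

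To make this norm at most $1/12$, replace the pairs $(u_i,v_i)$ by the $n^m$ pairs $(u_{i_1}\cdots u_{i_m},v_{i_1}\cdots v_{i_m})$ for a large $m$.
\end{proof}

Let $X:=[0,1]^F$ with product Lebesgue measure and the Bernoulli action of $F$. Set $P:=L^\infty(X)\rtimes F$. This is the II$_1$ factor $L(\Z\wr \bF_6)$, and we write $\rho_g$ for its canonical unitaries. With $p$ as in Lemma \ref{gap}, put
\[
\cH:=\ell^2\otimes L^2(X)\otimes pH,
\]
and let $M$ act on the last leg. This action is normal and unital, although possibly not faithful, and we omit it from the notation.

\begin{prop}\label{coupling}
There are a normal unital embedding
\[
P\subset \B(\ell^2\otimes L^2(X))\vt pM'p
\]
and a unitary representation $w$ of $F$ in the algebraic tensor product $M\odot P$ with the following properties.
\begin{enumerate}
\item There are pairwise orthogonal projections $(E_x)_{x\in F}$ on $\cH$, with sum $1$, that commute with $L^\infty(X)$ and satisfy $\rho_gE_x\rho_g^*=E_{gx}$.
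\item Each $w(g)$ is a finite sum $\sum_j a_j\otimes d_j\rho_g$, where the $a_j\in M$ are unitaries and the $d_j\in L^\infty(X)$ are projections with sum $1$.
\item The representation $w_0$ of $F$ on $\cH$, obtained from $w$ by the product map $M\odot P\to \B(\cH)$, has almost invariant unit vectors.
\end{enumerate}
\end{prop}

\begin{proof}
Choose independent, uniformly distributed random variables $j_t:[0,1]\to\{1,\ldots,n\}$, one for each free generator $t$ of $F$. A point $x\in X$ assigns the label $j_t(x_g)$ to the edge $(g,gt)$ of the Cayley tree of $F$. The labels of distinct edges are independent. Let $d_{t,i}$ be the indicator function of $\{x:j_t(x_e)=i\}$, and let $\Sigma$ be the Koopman representation of $F$ on $L^2(X)$.

On $L^2(X)\otimes pH$, let $L^\infty(X)$ act by multiplication, and define a representation of $F$ on the generators by
\[
\rho_t:=\Big(\sum_i d_{t,i}\otimes v_i\Big)(\Sigma_t\otimes 1).
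\]
This is a covariant pair. We have $\rho_g=V_g(\Sigma_g\otimes 1)$, where $V_g(x)$ is the ordered product of the unitaries $v_i^{\pm1}$ read from the labels along the geodesic $[e,g]$. By independence, the integral of $V_g(x)\otimes\overline{V_g(x)}$ is a product of $|g|$ factors, each equal to $\frac1n\sum_i v_i\otimes\overline{v_i}$ or to its adjoint. So, for each unit vector $\xi\in pH$,
\[
\sum_{g\in F}\int_X|\langle V_g(x)\xi,\xi\rangle|^2\,dx\leq \sum_{g\in F}12^{-|g|}=1+\sum_{m\geq 1}12\cdot 11^{m-1}\cdot 12^{-m}<\infty.
\]

On the algebraic crossed product, the vector state of $1\otimes \xi$ is
\[
\sum_g f_g\rho_g\mapsto \sum_g\int_X f_g(x)\langle V_g(x)\xi,\xi\rangle\,dx.
\]
By the estimate above and the Cauchy--Schwarz inequality, it is bounded for the norm of $L^2(P)$. It therefore extends to a normal functional on $P$, which is positive by Kaplansky's density theorem. Thus the cyclic subrepresentation generated by $1\otimes\xi$ extends normally to $P$. These subrepresentations span a dense subspace of $L^2(X)\otimes pH$, so the whole representation extends normally to $P$. It is faithful since $P$ is a factor. Tensoring with $\ell^2$ gives the desired embedding.

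The countably infinite amplification of a nonzero cyclic normal $P$-module is isomorphic to $\ell^2\otimes L^2(P)$. Hence $\cH$ is, as a $P$-module, a multiple of $L^2(P)=\bigoplus_{x\in F}\rho_xL^2(X)$. The projections onto the corresponding summands satisfy (1).

Define $w$ on the generators by $w(t):=\sum_i u_i\otimes d_{t,i}\rho_t$. The form described in (2) is preserved under products and inverses, so (2) holds. Finally, fix a unit vector $\zeta\in \ell^2$. Then
\[
w_0(t)(\zeta\otimes 1\otimes \xi_k)=\sum_i\zeta\otimes d_{t,i}\otimes u_iv_i\xi_k.
\]
By Lemma \ref{gap}, the vectors $\zeta\otimes 1\otimes\xi_k$ are almost invariant.
\end{proof}

\section{The main result}\label{main}

We record two elementary observations. First, let $k(x,y)=\alpha(x)^*\beta(y)$ be a $\B(\ell^2)$-valued kernel on $F$ with $\alpha,\beta$ bounded, and let $(E_x)$ be as in Proposition \ref{coupling}. The formula
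\[
m_k(a):=\Big(\sum_x E_x\otimes \alpha(x)\Big)^*(a\otimes 1)\Big(\sum_y E_y\otimes \beta(y)\Big)
\]
defines a normal map $m_k:\B(\cH)\to \B(\cH\otimes \ell^2)$. It is determined by its blocks
\[
(E_x\otimes 1)\,m_k(a)\,(E_y\otimes 1)=E_xaE_y\otimes k(x,y),
\]
and so $\|m_k\|_{\cb}\leq \|k\|_{\Sch}$.

Second, suppose that $\pi$ is a $*$-representation and that $\phi_0$ is a linear map into a von Neumann algebra $N$ on the same Hilbert space, with $\|\phi_0-\pi\|_{\cb}\leq \e$. Then
\begin{equation}\label{symmetrize}
\phi(a):=\frac{\phi_0(a)+\phi_0(a^*)^*}{2(1+\e)}
\end{equation}
is a self-adjoint complete contraction into $N$ with $\|\phi-\pi\|_{\cb}\leq 2\e$.

In what follows, $\kappa$ is the absolute constant of Proposition \ref{quasirep}.

\begin{thm}\label{mainthm}
Let $M$ be a non-injective von Neumann algebra. There is a II$_\infty$ factor $N\subset \B(\cK)$ such that, for every $\e>0$, there are a normal unital representation $\pi:M\to \B(\cK)$ and a normal self-adjoint complete contraction $\phi:M\to N$ satisfying:
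\begin{enumerate}
\item $\|\phi-\pi\|_{\cb}\leq 2\e$;
\item $\|\psi-\pi\|\geq \kappa-\e$ for every c.p.\ map $\psi:M\to N$.
\end{enumerate}
\end{thm}

\begin{proof}
We use the notation of Proposition \ref{coupling}. Set $\cK:=\cH\otimes \ell^2$ and $N:=(P\otimes 1)'=P'\vt \B(\ell^2)$. Given $\e$, take $U$, $Q$, and $k$ from Proposition \ref{quasirep}, and define
\[
W:=\sum_{x\in F}E_x\otimes U(x),\qquad \pi(a):=W^*(a\otimes 1)W,\qquad \phi_0(a):=\pi(a)+m_k(a).
\]
Then $W$ is unitary, $\phi_0$ is normal, and $\|\phi_0-\pi\|_{\cb}\leq \e$.

The $(x,y)$ block of $\phi_0(a)$ is $E_xaE_y\otimes Q(x^{-1}y)$. Since $a\in M$ commutes with $P$, each block commutes with $L^\infty(X)\otimes 1$, and conjugation by $\rho_g\otimes 1$ carries the $(x,y)$ block to the $(gx,gy)$ block. Hence $\phi_0(M)\subset N$. The map $\phi$ given by \eqref{symmetrize} satisfies (1).

Now let $\psi:M\to N$ be c.p. Its range commutes with $P\otimes 1$, so $a\otimes b\mapsto \psi(a)(b\otimes 1)$ extends to a c.p.\ map on $M\otimes_{\max}P$. Composing with $w$ gives a positive definite function $h:F\to \B(\cK)$. If $w(g)=\sum_j a_j\otimes d_j\rho_g$ is as in Proposition \ref{coupling}(2), then
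\[
h(g)=\sum_j\psi(a_j)(d_j\rho_g\otimes 1).
\]
Both $\psi(M)$ and $\pi(M)$ commute with the orthogonal projections $d_j\otimes 1$. Therefore $h(g)$ is within $\|\psi-\pi\|$ of $h_0(g):=\sum_j\pi(a_j)(d_j\rho_g\otimes 1)$. As $W$ commutes with each $d_j\otimes 1$,
\[
Wh_0(g)W^*=\Big(\sum_j a_jd_j\otimes 1\Big)\,W(\rho_g\otimes 1)W^*.
\]
By Proposition \ref{quasirep}(1), the operator
\[
W(\rho_g\otimes 1)W^*=\sum_x E_{gx}\rho_g\otimes U(gx)U(x)^*
\]
is within $\e$ of $\rho_g\otimes U(g)$. Since $\sum_j a_jd_j$ is unitary and $\sum_j a_jd_j\rho_g=w_0(g)$, we conclude that
\[
\|Wh(g)W^*-w_0(g)\otimes U(g)\|\leq \|\psi-\pi\|+\e\qquad (g\in F).
\]
The function $Wh(\cdot)W^*$ is positive definite, so Proposition \ref{quasirep}(3) yields $\|\psi-\pi\|+\e\geq \kappa$.
\end{proof}

Call a linear map $\phi$ \emph{$\e$-multiplicative} if $\|\phi(ab)-\phi(a)\phi(b)\|\leq \e\|a\|\|b\|$ for all $a,b$. A contraction within $\e$ of a $*$-homomorphism is $3\e$-multiplicative. A self-adjoint $\e$-multiplicative contraction is an $\e$-$*$-homomorphism.

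Nuclear C$^*$-algebras are amenable \cite{H83}, so Johnson's results apply to them.

\begin{fact}[Johnson {\cite[Theorem 3.1 and Section 7]{J88}}]\label{johnson}
Let $A$ be a nuclear C$^*$-algebra and $N$ a von Neumann algebra. For every $\gamma>0$ there is $\e>0$ such that every self-adjoint $\e$-multiplicative contraction $A\to N$ is within $\gamma$ of a $*$-homomorphism $A\to N$.
\end{fact}

\begin{cor}\label{nuclear}
For a C$^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is nuclear;
\item for every von Neumann algebra $N$ and $\gamma>0$, there is $\e>0$ such that every self-adjoint $\e$-multiplicative contraction $A\to N$ is within $\gamma$ of a $*$-homomorphism $A\to N$;
\item for every II$_\infty$ factor $N$, there is $\e>0$ such that every self-adjoint $\e$-multiplicative complete contraction $A\to N$ is within $\kappa/2$ of a c.p.\ map $A\to N$.
\end{enumerate}
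In particular, if $A$ is Ulam stable with respect to von Neumann algebras, then $A$ is nuclear.
\end{cor}

\begin{proof}
Fact \ref{johnson} is the implication (1)$\Rightarrow$(2). Clearly (2) implies (3), and so does Ulam stability.

Suppose that $A$ is not nuclear. Then $A^{**}$ is not injective (see \cite[Section 9.3]{BO}), and we apply Theorem \ref{mainthm} to it. The factor $N$ does not depend on $\e$, and $\phi|_A$ is $6\e$-multiplicative. Any c.p.\ map $\psi:A\to N$ has a normal c.p.\ extension $\tilde\psi:A^{**}\to N$. Since $\phi$ is also normal, Kaplansky's density theorem gives
\[
\|\psi-\phi|_A\|=\|\tilde\psi-\phi\|\geq \kappa-3\e.
\]
As $\e$ is arbitrary, (3) fails.
\end{proof}

\begin{nrmk}
The corollary applies to C$^*_r(\bF_2)$, to the Calkin algebra, and to $\B(\ell^2)$. Thus the stability theorem of \cite{AFT} for maps $\B(\ell^2)\to \B(\ell^2)$ does not extend to arbitrary von Neumann algebra targets.
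\end{nrmk}

\begin{nrmk}
If $A$ is separable, we may replace $pH$ by the smallest closed subspace that contains the vectors $\xi_k$ and is invariant under $A$ and the $v_i^{\pm1}$. Then $\cH$ is separable and $N\cong L(\Z\wr \bF_6)\vt \B(\ell^2)$. This one factor therefore detects nuclearity for all separable C$^*$-algebras.
\end{nrmk}

\section{Near inclusions and unstable targets}

For von Neumann algebras $M,N$ on the same Hilbert space, write $M\subset_\e N$ if every contraction in $M$ is within $\e$ of an element of $N$.

\begin{fact}[Christensen {\cite[Theorem 4.3]{Ch}}]\label{christensen}
For every $\gamma>0$ there is $\e>0$ such that, whenever $M$ is injective and $M\subset_\e N$, there is a unitary $u$ with $\|u-1\|\leq \gamma$ and $uMu^*\subset N$.
\end{fact}

\begin{cor}\label{near}
A von Neumann algebra $M$ is injective if and only if for every $\gamma>0$ there is $\e>0$ with the following property: whenever $M$ is faithfully and normally represented and $M\subset_\e N$, there is a unitary $u$ with $\|u-1\|\leq \gamma$ and $uMu^*\subset N$.
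\end{cor}

\begin{proof}
One direction is Fact \ref{christensen}. Suppose that $M\subset \B(H)$ is not injective, and take $N$ and $\pi$ from Theorem \ref{mainthm}. The representation $\tilde\pi:=\pi\oplus\operatorname{id}$ is faithful and normal, and $\tilde\pi(M)\subset_{2\e}N\oplus M$. If $u\tilde\pi(M)u^*\subset N\oplus M$, then the first component of $u\tilde\pi(\cdot)u^*$ is a $*$-homomorphism $M\to N$ within $2\|u-1\|$ of $\pi$. Hence $\|u-1\|\geq (\kappa-\e)/2$.
\end{proof}

In Theorem \ref{mainthm} we deformed $M$ and kept $P$ fixed. Doing the opposite gives a result in which the target is prescribed.

\begin{thm}\label{targets}
Let $N$ be a properly infinite von Neumann algebra that is not injective. For every $\eta>0$, there is a normal self-adjoint $\eta$-multiplicative complete contraction $L(\Z\wr\bF_6)\to N$ whose distance from every $*$-homomorphism $L(\Z\wr\bF_6)\to N$ is at least $\kappa/4$.
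\end{thm}

\begin{proof}
Put $N$ in standard form and apply Proposition \ref{coupling} to the non-injective algebra $M:=N'$. Since $N$ is properly infinite, it is isomorphic to
\[
\tilde N:=\B(\ell^2\otimes L^2(X))\vt N\vt \B(\ell^2).
\]
We also write $p$ for $1\otimes p\otimes 1$. Then $p\tilde Np$ acts on $\cH\otimes \ell^2$, contains $P\vt \B(\ell^2)$, and commutes with $M\otimes 1$.

Take $U,Q,k$ from Proposition \ref{quasirep} for a small $\e$. Set $k'(x,y):=k(x^{-1},y^{-1})$ and $W:=\sum_x E_x\otimes U(x^{-1})$. For $b\in P$, define
\[
\phi_0(b):=W^*(b\otimes 1)W+m_{k'}(b).
\]
The map $\phi_0$ is normal and is within $\e$ of a $*$-representation in the completely bounded norm. The $(x,y)$ block of $\phi_0(b)$ is $E_xbE_y\otimes Q(xy^{-1})$. For $d\in L^\infty(X)$, the operator $E_xd\rho_gE_y$ vanishes unless $x=gy$, so
\[
\phi_0(d\rho_g)=d\rho_g\otimes Q(g).
\]
By normality, $\phi_0(P)\subset P\vt \B(\ell^2)\subset \tilde N$.

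Let $\psi:P\to \tilde N$ be a $*$-homomorphism and put $\gamma:=\|\psi-\phi_0\|+\e$. Then $\|\psi(d\rho_g)-d\rho_g\otimes U(g)\|\leq \gamma$ for all $g\in F$ and all unitaries $d\in L^\infty(X)$. Average $\psi(d)(d^*\otimes 1)$ over these unitaries with an invariant mean. We obtain a contraction $T=Tp\in \tilde N$ such that
\[
\|T-p\|\leq \gamma\qquad\text{and}\qquad \psi(d)T=T(d\otimes 1)\quad (d\in L^\infty(X)).
\]
The c.p.\ map $\psi_1:=T^*\psi(\cdot)T:P\to p\tilde Np$ thus satisfies
\[
\psi_1(db)=(d\otimes 1)\psi_1(b)\qquad\text{and}\qquad \|\psi_1(\rho_g)-\rho_g\otimes U(g)\|\leq 3\gamma.
\]
Its range commutes with $M\otimes 1$. As in the proof of Theorem \ref{mainthm}, it follows that
\[
h(g):=\sum_j(a_j\otimes 1)\psi_1(d_j\rho_g)=\Big(\sum_j a_jd_j\otimes 1\Big)\psi_1(\rho_g)
\]
is positive definite, where $w(g)=\sum_j a_j\otimes d_j\rho_g$. Moreover, $h(g)$ is within $3\gamma$ of $w_0(g)\otimes U(g)$. Proposition \ref{quasirep}(3) gives $\|\psi-\phi_0\|\geq \kappa/3-\e$.

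The map $\phi$ obtained from $\phi_0$ by \eqref{symmetrize} is $6\e$-multiplicative and is within $3\e$ of $\phi_0$. It has the required properties once $\e$ is small enough.
\end{proof}

We have not addressed the stability of nonlinear maps on nuclear algebras. There is also a variant of the linear problem that our argument does not reach. Johnson \cite{J88} considered approximation by bounded homomorphisms that need not preserve adjoints, whereas our obstruction depends on positivity.

\begin{question}
Let $A$ be a non-nuclear C$^*$-algebra. Is there a sequence of contractions from $A$ into a von Neumann algebra whose multiplicative defects tend to $0$ and which stay a fixed distance from all bounded algebra homomorphisms?
\end{question}

\end{document}
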